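\documentclass[10pt,twoside]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\C}{{\bf C}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newenvironment{Pf}{\medskip \noindent {\bf Proof: }}
   {\hfill $\diamondsuit$ \medskip}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1}: #2\nopagebreak\smallskip}

\begin{document}

\title{The full isometry group of a compact Lorentz manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

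\section{Introduction}

The isometry group of a compact Lorentz manifold is a Lie group, but it can be noncompact, and it can have infinitely many components. Since the work of Zimmer \cite{Zi} and Gromov \cite{Gr}, two problems have guided the subject: to list the groups that occur, and to describe the manifolds on which the large ones act. The first problem was solved in the 1990s for the identity component. This paper solves it for the whole group, up to finite index and compact kernel. The metric is only assumed to be smooth.

The answer involves warped products and a classical family of lattices.

\begin{defn}
Let $N$ be a Lorentz manifold, $L$ a Riemannian manifold, and $h$ a positive function on $L$. The \emph{warped product} $N\times_h L$ is $N\times L$ with the metric $h^2g_N+g_L$.
\end{defn}

\begin{defn}
Let $K\subset\R$ be a totally real number field, with ring of integers $\mathcal{O}_K$. A quadratic form $q$ over $K$ is \emph{admissible} if it has signature $(1,d)$ with $d\geq 2$ and all its other Galois conjugates are definite. Then $O(q,\mathcal{O}_K)$ is a lattice in $O(1,d)$, called \emph{arithmetic of simplest type}.
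\end{defn}

\subsection{Connected case}

Zimmer showed that $SL_2(\R)$ is, locally, the only noncompact simple group that acts isometrically on a compact Lorentz manifold \cite{Zi}. Adams and Stuck \cite{AS} and Zeghib \cite{Ze0} then found all possible Lie algebras of isometry groups (Theorem \ref{asz} below). Melnick studied the connected isometry group of the universal cover. For complete, aspherical, real-analytic manifolds on which this group is semisimple, she obtained an orbibundle structure \cite{Me}, parallel to the Riemannian theorem of Farb and Weinberger \cite{FW}. None of these results controls the group of components.

\subsection{General case}

D'Ambra proved that the isometry group is compact when the manifold is real-analytic and simply connected \cite{DA}. Zeghib attached totally geodesic lightlike foliations to any noncompact isometry group \cite{Ze1}, and showed that an abundance of them forces a warped product \cite{Ze2}. Piccione and Zeghib treated manifolds with a somewhere timelike Killing field \cite{PZ}, and Frances classified the three-dimensional manifolds with noncompact isometry group \cite{Fr1}.

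The closest earlier result is due to Frances \cite{Fr2}. He proved that an isometry group containing a closed subgroup of exponential growth is virtually a compact extension of $PSL_2(\R)$ or of a Kleinian group. He also proved that finitely generated discrete subgroups either contain a free group or are virtually nilpotent. He asked which Kleinian groups occur, and pointed out that it was not known whether the isometry group is always compactly generated. The following theorem answers both questions.

\begin{thm}
\label{mainthm}
Let $M$ be a compact, connected, smooth Lorentz manifold of dimension $n\geq 3$, and let $G=\Isom(M)$. There are a finite-index subgroup $G_1\subseteq G$ and a compact normal subgroup $C\lhd G_1$ such that exactly one of the following holds.

\smallskip
{\bf A. Euclidean.} $G_1/C$ is isomorphic to a closed cocompact subgroup of the group of Euclidean motions of $\R^k$, for some $k\geq 0$.

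\smallskip
{\bf B. Simple.} $G_1/C\cong PSL_2(\R)$.

\smallskip
{\bf C. Arithmetic.} $G_1/C$ is isomorphic to a finite-index subgroup of $O(q,\mathcal{O}_K)$, for an admissible form $q$ of signature $(1,d)$ with $d\leq n-1$. The universal cover of $M$ is then a warped product $\R^{1,d}\times_h L$.
\end{thm}

Modulo the identity component, therefore, no compact Lorentz manifold has a kind of symmetry not already seen on a flat torus.

\begin{cor}
\label{maincor}
The isometry group $G$ of a compact Lorentz manifold of dimension at least $3$ is compactly generated, and $G/G^0$ is finitely presented. Up to finite index and finite kernel, the groups $G/G^0$ that occur are exactly the groups $\Z^r$, $r\geq 0$, and the arithmetic lattices of simplest type in $O(1,d)$, $d\geq 2$. All of them occur for flat tori.
\end{cor}

In particular, the Kleinian group in Frances' theorem is always a lattice in some $O(1,d)$. It is never a nonarithmetic lattice, and never one of the other arithmetic types. The theorem does not describe the geometry of $M$ in case {\bf A}.

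\medskip
{\bf Proof Outline} for Theorem \ref{mainthm}:

\begin{itemize}
\item As in \cite{Gr}, \cite{Me}, and \cite{Fr2}, we restrict $G$ to one orbit $O$ of the local Killing fields (Section \ref{section.orbit}). This orbit has finite volume, but is not known to be closed. Its isotropy is of boost, unipotent, or semisimple type.

\item For boost isotropy, the average rate of expansion is a proper homomorphism to $\R$. For unipotent isotropy, the Killing fields tangent to a limit foliation are complete. Auslander's theorem and Poincar\'e recurrence then give {\bf A} (Proposition \ref{solvable} and Section \ref{section.unipotent}).

\item For semisimple isotropy, $O$ is covered by a warped product with a flat or anti-de Sitter factor. Either {\bf A} holds again, or the derivative of $G$ along $O$ is given by a Zariski dense representation in $PO(1,d)$ (Section \ref{section.semisimple}).

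\item In the last case the limit foliations carry the structure from $O$ to all of $M$ (Section \ref{section.propagation}). We can then construct enough isometries of $M$ to fill out an arithmetic group (Section \ref{section.arithmetic}).
\end{itemize}

\section{Notation}

Throughout, $M$ and $G$ are as in Theorem \ref{mainthm}, and $\la\, ,\ra$ is the metric. Fix a unit timelike vector field $s$ on $M$, defined up to sign. Norms $|\cdot|$ and lengths of paths refer to the Riemannian metric $\la\, ,\ra+2\la s,\cdot\ra^2$.

Fix a basis $e_0,\ldots,e_{n-1}$ of $\R^{1,n-1}$ in which $e_0$ and $e_{n-1}$ are null, and the other vectors are orthonormal and orthogonal to these two. Let $\pi:\widehat{M}\to M$ be the bundle of Lorentz frames $p=(p_0,\ldots,p_{n-1})$ modelled on this basis. The group $G$ acts freely and properly on $\widehat{M}$.

The stabilizer of $\R e_0$ in $O(1,n-1)$ has Lie algebra $\mathfrak{p}$. Its unipotent radical is $U_0$, with Lie algebra $\mathfrak{u}_0\cong\R^{n-2}$. A \emph{boost} scales two null lines by inverse positive factors and fixes their orthogonal complement.

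Algebraic groups are linear and real, and are identified with their real points. The unipotent radical of ${\bf A}$ is ${\bf A}_u$. A subgroup of $PO(1,d)$ is called Zariski dense if its Zariski closure contains the identity component.

\section{Background and Terminology}

\subsection{Isometry groups}

\begin{thm}[Adams and Stuck \cite{AS}, Zeghib \cite{Ze0}]
\label{asz}
The Lie algebra of $G$ is the direct sum of a compact semisimple algebra, an abelian algebra, and an algebra that is trivial, Heisenberg, oscillator, or $\mathfrak{sl}_2(\R)$.
\end{thm}

\begin{thm}[Frances \cite{Fr2}, Theorem A]
\label{frances}
If $G$ has a closed, compactly generated subgroup of exponential growth, then $G$ is virtually an extension, by a compact group, of $PSL_2(\R)$ or of a discrete subgroup of some $PO(1,d)$.
\end{thm}

If the summand $\mathfrak{sl}_2(\R)$ is present, then Theorem \ref{frances} gives case {\bf B}. If $G$ is compact, then case {\bf A} holds with $k=0$. \emph{From now on we assume that $G$ is noncompact and that its Lie algebra does not contain $\mathfrak{sl}_2(\R)$.}

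\subsection{Limit foliations}

\begin{thm}[Zeghib \cite{Ze1}]
\label{limitfol}
Let $f_k$ be a divergent sequence of isometries of a compact Lorentz manifold. After passing to a subsequence, there is a codimension-one foliation $\F$, with Lipschitz tangent field and totally geodesic lightlike leaves, with the following property. At every point $x$, the norm of $D_xf_k$ tends to infinity, and the null line most contracted by $D_xf_k$ converges to $\F^\perp(x)=(T_x\F)^\perp$.
\end{thm}

We call $\F$ a \emph{limit foliation}. The line field $\F^\perp$ is parallel along the leaves of $\F$.

A tensor is \emph{tame} along a null line $\ell$ if it stays bounded under a one-parameter semigroup of boosts contracting $\ell$. This does not depend on the choice of the second null line. We will use three facts.
\begin{itemize}
\item A continuous $G$-invariant tensor field is tame along $\F^\perp$, by the Cartan decomposition of $D_xf_k$.
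\item A tensor fixed by a nontrivial element of $U_0$ is tame along $\R e_0$, by the representation theory of $\mathfrak{sl}_2$.
\item A tensor that is tame along two distinct lines is fixed by the corresponding boosts.
\end{itemize}

\begin{thm}[Zeghib \cite{Ze2}, Theorems 1.1 and 1.2]
\label{warped}
Let $O$ be a compact real-analytic Lorentz manifold. Suppose that infinitely many germs of totally geodesic lightlike hypersurfaces pass through each point. Then the universal cover of $O$ is a warped product $N\times_hL$, where $L$ is a complete Riemannian manifold and $N$ is a complete Lorentz manifold of constant curvature and dimension at least $3$. On a nonempty open set, the tangent space of $N$ is spanned by the normals to these hypersurfaces.
\end{thm}

This theorem is used in the same form in \cite{Me}. We will apply it only when $O$ is locally homogeneous, so that the last assertion holds at every point.

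\subsection{Solvable groups}

\begin{thm}[Auslander; see \cite{Ra}, 8.24]
\label{auslander}
Let $H$ be a Lie group and $J$ a closed, connected, solvable, normal subgroup. If $\Delta\subset H$ is closed and $\Delta^0$ is solvable, then $(\overline{\Delta J})^0$ is solvable.
\end{thm}

A simply connected solvable Lie group $S$ is a closed, Zariski dense subgroup of a solvable algebraic group ${\bf S}$, its \emph{algebraic hull}, with the following properties (\cite{Ra}, Chapter IV, and \cite{Ba}). For each maximal torus ${\bf T}$, the group $S$ is simply transitive on ${\bf S}/{\bf T}$. The nilradical of $S$ lies in ${\bf S}_u$. Automorphisms of $S$ extend to ${\bf S}$.

\begin{lmm}[compare \cite{FG}]
\label{cocompact}
Let $\Delta\subset{\bf S}$ be a subgroup with Zariski closure ${\bf D}={\bf D}_u\rtimes{\bf T}_D$. Then $\Delta$ acts cocompactly on ${\bf D}/{\bf T}_D$.
\end{lmm}

\begin{Pf}
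We may assume ${\bf D}$ is Zariski connected. The group $[\Delta,\Delta]$ is Zariski dense in the unipotent group $[{\bf D},{\bf D}]$, hence cocompact in it. The quotient ${\bf D}/[{\bf D},{\bf D}]$ is the product of a torus and a vector space, and the projection of $\Delta$ spans the vector space.
\end{Pf}

\begin{lmm}
\label{JGamma}
Let $J$ be a closed, simply connected, nilpotent, normal subgroup of a Lie group $H$, and let $\Gamma\subset H$ be discrete. There is a connected subgroup $J_\Gamma\subseteq J$, normalized by $\Gamma$, such that $\Gamma$ is cocompact in $\overline{\Gamma J_\Gamma}$. If $J_\Gamma$ is trivial, then $\Gamma\to H/J$ is proper.
\end{lmm}

\begin{Pf}
Let $S$ be the universal cover of the solvable group $(\overline{\Gamma J})^0$, and let $\Gamma_1\subset S$ be the preimage of $\Gamma$. Let ${\bf A}$ be the Zariski closure of $\Gamma_1$ in ${\bf S}$. Put $J_\Gamma=J\cap{\bf A}$. This is a unipotent algebraic group, so it is connected, and it is normalized by $\Gamma$.

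By Lemma \ref{cocompact}, each $j\in J_\Gamma$ is $\gamma ct$, with $\gamma\in\Gamma_1$, with $c$ in a fixed compact set, and with $t$ in a fixed maximal torus ${\bf T}$. Since $S/J$ is simply transitive on ${\bf S}/J{\bf T}$, the element $\gamma$ is bounded modulo $J$. Then $t$ is bounded modulo $J$, hence bounded. This proves cocompactness.

If $J_\Gamma$ is trivial, then ${\bf A}\to{\bf S}/J$ is a closed embedding. So only finitely many elements of $\Gamma$ are close to the identity modulo $J$.
\end{Pf}

\subsection{Rational cohomological dimension}

A group acting smoothly and properly discontinuously on a contractible $m$-manifold has rational cohomological dimension at most $m$, with equality exactly when the action is cocompact (see \cite{Br}, Chapter VIII, and \cite{Me}). We use this fact once, in the manner of \cite{KR} and \cite{FW}.

\section{Examples: flat tori}
\label{section.examples}

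Let $Q$ be a Lorentz form on $\R^n$. The group of components of the isometry group of $(\R^n/\Z^n,Q)$ is the stabilizer of $Q$ in $GL_n(\Z)$. Two choices of $Q$ give all the groups in Corollary \ref{maincor}.

First let $q=2x_0x_{r+1}+x_1^2+\cdots+x_r^2$ and $Q=q+tx_0^2$, with $t$ irrational and $r\geq1$. An integral matrix preserving $Q$ preserves both $q$ and $x_0^2$. These matrices form a group that is virtually $\Z^r$.

Next let $q$ be admissible. Embed $\mathcal{O}_K^{d+1}$ as a lattice in $\bigoplus_\sigma\R^{d+1}$, where $\sigma$ runs over the embeddings of $K$. Let $Q=q+\sum_{\sigma\neq id}t_\sigma q^\sigma$, where the $t_\sigma$ are algebraically independent and each $t_\sigma q^\sigma$ is positive definite. An automorphism of the lattice preserving $Q$ preserves each $q^\sigma$. It then preserves each summand, so it is $K$-linear. The group of components is $O(q,\mathcal{O}_K)$.

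\section{Two criteria for the Euclidean case}

\begin{lmm}
\label{sign}
Let a Lie group act properly by automorphisms of a principal $\R$-bundle over a compact connected manifold $B$, preserving a probability measure on $B$. Then the group has a proper homomorphism to $\R$.
\end{lmm}

\begin{Pf}
In a trivialization, $f(x,t)=(fx,t+\chi(f,x))$. The integral of $\chi(f,\cdot)$ is a homomorphism. By properness, $|\chi(f,x)|\to\infty$ uniformly in $x$ as $f\to\infty$. Since $B$ is connected, the sign of $\chi(f,\cdot)$ is then constant, so the integral tends to infinity as well.
\end{Pf}

The second criterion uses the following data, which we call a \emph{solvable model} for the group $\widehat{G}/\Gamma$.

\begin{enumerate}
\item A Lie group $H$ acts freely and properly on a manifold $Q$. It has a closed, connected, solvable, normal subgroup $J$ and a closed subgroup $\widehat{G}$. The subgroup $\Gamma\lhd\widehat{G}$ is discrete.

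\item A group $I$, equal to $\R^r$ or to $\R\ltimes\R^r$ with $\R$ acting by homotheties, acts freely on $Q$ on the right and commutes with $H$. The orbits of $I$ lie in orbits of $J$. Those of $\R^r$ lie in orbits of the nilradical of $J$.

\item For some Borel set $Q^+\subseteq Q$, invariant under $\Gamma$ and $I$, the quotient $\Gamma\backslash Q^+/I$ has a Borel cross-section and carries a $\widehat{G}$-invariant probability measure. Here $Q^+$ need only be $\widehat{G}$-invariant up to null sets.
\end{enumerate}

\begin{propn}
\label{solvable}
Suppose a finite-index subgroup of $G$ has a proper homomorphism onto a group with a solvable model. Then case {\bf A} holds.
\end{propn}

\begin{Pf}
Let $C_0\lhd G$ be the compact semisimple factor of $G^0$ given by Theorem \ref{asz}, and let $G'$ be its centralizer. Then $G'C_0$ has finite index in $G$, and $(G')^0$ is solvable. Shrinking $\widehat{G}$, we may assume that $\widehat{G}/\Gamma$ is the image of a finite-index subgroup of $G'$. In particular $\widehat{G}^0$ is solvable.

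\step{1}{Reduction to a connected solvable group.}

By Theorem \ref{auslander}, $S=(\overline{\widehat{G}J})^0$ is solvable. The discrete group $\widehat{G}S/\Gamma S$ acts properly on $\Gamma S\backslash Q$. The measure in (3) projects to an invariant probability measure on this manifold, so the discrete group is finite. Hence $(\widehat{G}\cap S)/(\Gamma\cap S)$ has finite index in $\widehat{G}/\Gamma$.

Let $\widehat{G}_1$ and $\Gamma_1$ be the preimages of $\widehat{G}$ and $\Gamma$ in the universal cover of $S$. Let ${\bf B}$ and ${\bf A}\lhd{\bf B}$ be their Zariski closures in the algebraic hull ${\bf S}$. Choose maximal reductive subgroups ${\bf T}_A\subseteq{\bf T}_B$, inside a maximal torus ${\bf T}$ of ${\bf S}$.

The group $\widehat{G}_1$ acts properly on ${\bf B}/{\bf T}_B\subseteq{\bf S}/{\bf T}$. By Lemma \ref{cocompact} it acts cocompactly, and $\Gamma_1$ is cocompact on ${\bf A}/{\bf T}_A$. Therefore $\widehat{G}_1/\Gamma_1$ acts properly and cocompactly on
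$$E={\bf B}/{\bf A}{\bf T}_B\cong{\bf B}_u/{\bf A}_u .$$

\step{2}{The group ${\bf B}_u/{\bf A}_u$ is abelian.}

Let $\Delta$ be a countable dense subgroup of $\widehat{G}_1$. By Poincar\'e recurrence there is a point $q\in Q$ with the following property. For each $g\in\Delta$ there are $m_k\to\infty$, $\gamma_k\in\Gamma$, and $i_k\in I$ with $\gamma_kg^{m_k}q\,i_k\to q$.

The formula $q\,i=j(i)q$ defines a homomorphism $j:I\to J$, which we lift to the universal cover of $S$. Since $H$ acts freely and properly, $\gamma_kg^{m_k}j(i_k)\to1$ in $\widehat{G}S$. Thus we may take $\gamma_k\in\Gamma_1$, with convergence in ${\bf S}$.

Let ${\bf I}$ be the Zariski closure of $j(I)$. The subgroup $j(\R^r)$ is unipotent, and the extra factor $\R$, if present, acts on it semisimply. So ${\bf I}_u$ is abelian.

Fix $g\in\Delta$, and let ${\bf A}_g$ be the algebraic group generated by ${\bf A}$ and $g$. Its orbit through the base point of ${\bf S}/{\bf I}$ is locally closed. Hence $g^{m_k}\to1$ in the abelian algebraic group ${\bf A}_g/{\bf A}({\bf A}_g\cap{\bf I})$. The image of $g$ there must be semisimple. So the unipotent part of $g$ lies in ${\bf A}_u({\bf B}_u\cap{\bf I})$.

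The unipotent parts of the elements of $\Delta$ generate ${\bf B}_u$ as an algebraic group. Indeed, they generate a normal subgroup, and in the quotient $\Delta$ is abelian and consists of semisimple elements. Thus ${\bf B}_u={\bf A}_u({\bf B}_u\cap{\bf I})$, which proves the claim.

\step{3}{The action on $E$ is isometric.}

Now $E$ is a vector space, and $\widehat{G}_1$ acts by affine maps with linear parts in the diagonalizable group ${\bf T}_B$. Suppose some element $g$ has an eigenvalue of modulus different from $1$. Let $E'$ be the quotient of $E$ corresponding to all such eigenvalues. Then $g$ has a unique fixed point in $E'$, and by cocompactness some element $g'$ moves it.

The commutator $t=[g,g']$ is a translation of $E$ that is nontrivial on $E'$. For a suitable power $g_0$ of $g$, the products of distinct elements among $g_0^itg_0^{-i}$, $1\leq i\leq m$, give $2^m$ uniformly separated translations of word length $O(m)$. So $G$ has a closed, compactly generated subgroup of exponential growth. But $G$ is amenable by Step 1, and amenable discrete subgroups of $PO(1,d)$ are virtually abelian. This contradicts Theorem \ref{frances}.

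The linear parts therefore preserve a Euclidean structure. We have obtained a proper, cocompact, isometric action on $E$ of a finite-index subgroup $G''\subseteq G'$. The finite normal subgroup $G''\cap C_0$ acts trivially, because its fixed set is a nonempty invariant affine subspace. So the action extends to $G''C_0$, with $C_0$ acting trivially.
\end{Pf}

\section{A generic orbit}
\label{section.orbit}

The Levi-Civita connection identifies each $T_p\widehat{M}$ with $\mathfrak{o}(1,n-1)\oplus\R^{1,n-1}$. A pair $(A,v)$ thus defines a \emph{constant vector field} on $\widehat{M}$. Brackets are given by
\begin{equation}
\label{bracket}
[(A,v),(A',v')]=\big([A,A']-R(v,v'),\ Av'-A'v\big),
\end{equation}
where $R$ is the curvature read in the frame $p$.

Let $\kappa_j=(R,\nabla R,\ldots,\nabla^jR)$, viewed as an equivariant map on $\widehat{M}$. The kernel $\mathfrak{h}_j(p)$ of its differential depends only on $\kappa_{j+1}(p)$. Choose $j$ so that $\min_p\dim\mathfrak{h}_j(p)$ is as small as possible. Among the frames attaining this minimum, take those at which $\mathfrak{h}_j(p)\cap\mathfrak{o}(1,n-1)$ has least dimension. They form the preimage of a nonempty open set $\Omega\subseteq M$, and this preimage is a union of fibers of $\kappa=\kappa_{j+1}$.

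Over $\Omega$ we have $\mathfrak{h}_j=\mathfrak{h}_{j+1}=\cdots$, and $\kappa$ has constant rank. By the integrability theorem (\cite{No}, \cite{Gr}; see also \cite{Fr1}), every element of $\mathfrak{h}_j(p)$ is the value of the lift of a local Killing field. The orbits of the local Killing fields foliate $\Omega$.

Let $P$ be a component of a fiber $\kappa^{-1}(w)$ over $\Omega$. It is a closed submanifold of $\widehat{M}$. Its tangent bundle is trivialized by a Lie algebra $\mathfrak{h}$ of constant vector fields. The projection $O=\pi(P)$ is an orbit of the local Killing fields. The map $P\to O$ is a principal bundle, whose group $I_w$ has finite index in the stabilizer of $w$.

\begin{propn}
\label{goodorbit}
One can choose $P$ so that a finite-index subgroup $G_0\subseteq G$ preserves $P$, and so that $O$ has a finite smooth volume invariant under $G_0$ and under the local Killing fields. The isotropy is then of one of three types.
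\begin{enumerate}
\item \emph{Boost:} $I_w^0$ is the product of a compact group and a one-parameter group of boosts. The orbit $O$ is compact.
\item \emph{Unipotent:} after conjugation, $I_w$ is a semidirect product of a compact group with a nontrivial connected subgroup $U\subseteq U_0$.
\item \emph{Semisimple:} $I_w$ contains a standard $SO^0(1,d)$ with $d\geq2$. The orbit $O$ is a compact, locally homogeneous Lorentz manifold.
\end{enumerate}
\end{propn}

\begin{Pf}
Orbits of algebraic actions are locally closed. So we can disintegrate the volume of $\Omega$ along the sets $\pi(\kappa^{-1}(w))$. Almost every conditional probability measure is $G$-invariant. In a foliated chart it is a countable combination of the conditional measures on plaques, which are smooth and invariant under local Killing fields. Choose an orbit $O$ of positive mass. It has finitely many $G$-translates, and finitely many components of $\kappa^{-1}(w)$ lie over it. This proves the first assertion.

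If $I_w$ were compact, $G_0$ would act properly on $P$ preserving a finite measure, and $G$ would be compact. A noncompact connected subgroup of $O(1,n-1)$ either fixes a null line or contains a standard $SO^0(1,d)$ with $d\geq2$ \cite{CG}. If $I_w^0$ fixes a null line, it is a semidirect product of a unipotent group with a compact group and possibly a group of boosts, because the stabilizer of $w$ is algebraic. A vector fixed by the boosts and by a unipotent group of dimension $r\geq1$ has compact orbit under the corresponding $SO^0(1,r+1)$, so it is fixed by this group. This gives the three types.

Suppose $w$ is fixed by the boosts preserving $\R e_0$ and $\R e_{n-1}$. By the Iwasawa decomposition, the orbit of $w$ is the saturation of $U_0w$ by a compact group. Orbits of unipotent groups are closed, so the orbit of $w$ is closed. It follows that $O$ is compact.

Finally, let $Y$ be a local Killing field vanishing at $x\in O$. It is tangent to the foliation by orbits, so the image of $\nabla Y$ at $x$ lies in $T_xO$. In the semisimple case, $T_xO$ therefore contains $\R^{1,d}$.
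\end{Pf}

\section{Proof of main theorem}

Fix $P$, $O$, and $G_0$ as in Proposition \ref{goodorbit}. For boost isotropy, divide $P$ by the maximal compact subgroup of $I_w^0$. The quotient is a principal $\R$-bundle over a finite connected cover of $O$, and $G_0$ acts properly on it. Lemma \ref{sign} gives case {\bf A}. Two types remain.

\subsection{Unipotent isotropy}
\label{section.unipotent}

We construct a solvable model for $G_0$. Let $\mathfrak{u}$ be the Lie algebra of $U$, and let $\F$ be a limit foliation. The tensor $w$ is tame along $\R e_0$ and is fixed by no boost. So $\F^\perp$ is spanned by $p_0$ at each $p\in P$.

\step{1}{A nilpotent ideal.}

Put
$$\mathfrak{f}=\{(A,v)\in\mathfrak{h}: v\perp e_0\},\qquad
\mathfrak{a}=\{(A,v)\in\mathfrak{h}: A\in\mathfrak{u}_0,\ v\in\R e_0\}.$$
Since $\F^\perp$ is parallel along leaves, $A\in\mathfrak{p}$ whenever $(A,v)\in\mathfrak{f}$. Tameness of $R$ gives $R(v,e_0)\in\mathfrak{u}_0$ for $v\perp e_0$. By (\ref{bracket}), $\mathfrak{f}$ is a subalgebra of codimension at most one, and $\mathfrak{a}$ is an abelian ideal of $\mathfrak{f}$ containing $\mathfrak{u}$.

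Let $\mathfrak{f}_0$ be the largest ideal of $\mathfrak{h}$ contained in $\mathfrak{f}$, and let $\mathfrak{j}$ be the nilradical of $\mathfrak{f}_0$. Then $\mathfrak{j}$ is an ideal of $\mathfrak{h}$, and it contains $\mathfrak{a}\cap\mathfrak{f}_0$.

\step{2}{The fields in $\mathfrak{f}$ are complete on $P$.}

Define functions on $P$ by
$$y=\frac{1}{|\la s,p_0\ra|},\qquad b_i=\frac{\la s,p_i\ra}{\la s,p_0\ra}\quad(1\leq i\leq n-2).$$
A subset of $P$ is relatively compact exactly when $y$, $1/y$, and $b=(b_i)$ are bounded on it.

We claim that $1/y$ is bounded on all of $P$. Otherwise there are $u_k\in U_0$, and boosts $a_k$ expanding $e_0$ by factors tending to infinity, such that $a_ku_kw$ is bounded. Then $u_kw$ converges to the boost-invariant component of $w$. Since $U_0w$ is closed, this component lies in $U_0w$, and $w$ is fixed by a boost. This is a contradiction.

The vectors $yp_0$ and $\bar{p}_i=p_i-b_ip_0$ have bounded norm. Consider an integral curve of $(A,v)\in\mathfrak{f}$, and let $\dot{x}$ be the velocity of its projection to $M$. Then $|\dot{x}|\leq C(1+(1+|b|)/y)$. Differentiating, and using $A\in\mathfrak{p}$, gives
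\begin{equation}
\label{ode}
\dot{y}=\pm y\la\nabla_{\dot{x}}s,yp_0\ra+O(y),\qquad
\dot{b}_i=\pm y\la\nabla_{\dot{x}}s,\bar{p}_i\ra+O(1+|b|).
\end{equation}
Hence $|\dot{y}|+|\dot{b}|\leq C(1+y+|b|)$. The curve cannot leave every compact set in finite time.

\step{3}{The case $\mathfrak{u}\subseteq\mathfrak{f}_0$.}

Let $Q$ be the universal cover of $P$. Let $H$ be the group of diffeomorphisms of $Q$ preserving the constant vector fields. It is a Lie group acting freely and properly. It contains the group $\widehat{G}$ of lifts of $G_0$ as a closed subgroup, with $\widehat{G}/\Gamma=G_0$ for $\Gamma=\pi_1(P)$.

A developing map sends $Q$ to the simply connected group with Lie algebra $\mathfrak{h}$. By Step 2, it maps each leaf of $\mathfrak{j}$ diffeomorphically onto a coset of the normal subgroup $J=\exp\mathfrak{j}$. The right-invariant fields of $J$ are tangent to these cosets, so they pull back to complete fields on $Q$. They realize $J$ as a closed normal subgroup of $H$, whose orbits are the leaves of $\mathfrak{j}$.

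If $\mathfrak{u}\subseteq\mathfrak{f}_0$, then $\mathfrak{u}\subseteq\mathfrak{j}$. The space $P/U$ is a compact bundle over $O$, so it has finite invariant volume. Taking $I=U$ gives a solvable model.

\step{4}{The case $\mathfrak{u}\not\subseteq\mathfrak{f}_0$.}

By Lie's classification of transitive actions on the line, a nonzero quotient $\mathfrak{h}/\mathfrak{f}_0$ is $\R$, the affine algebra, or $\mathfrak{sl}_2(\R)$. Since $\ad\mathfrak{u}$ is nilpotent, only the last is possible here. The image of $\mathfrak{f}$ is a Borel subalgebra, and the image of $\mathfrak{u}$ is its nilradical. Also $\mathfrak{j}$ is now the nilradical of $\mathfrak{h}$.

Let $\mathfrak{u}_1=\mathfrak{u}\cap\mathfrak{f}_0$, and choose $Y\in\mathfrak{u}$ nonzero and orthogonal to $\mathfrak{u}_1$. Choose an element of $\mathfrak{h}\setminus\mathfrak{f}$ and let $X\in\mathfrak{f}$ be its bracket with $Y$, scaled so that
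$$Z=[X,Y]-2Y\in\mathfrak{f}_0 .$$
Under $\mathfrak{u}_0\cong e_0^\perp/\R e_0$, the $v$-component of $X$ is a nonzero multiple of $Y$. By (\ref{bracket}), the $v$-component of $Z$ is a nonzero multiple of $e_0$. Thus $\mathfrak{a}=\R Z\oplus\mathfrak{u}$, and $\R Z\oplus\mathfrak{u}_1\subseteq\mathfrak{j}$. For $\beta\in\mathfrak{u}$ write
$$[X,\beta]=\psi(\beta)Z+m(\beta),\qquad m(\beta)\in\mathfrak{u}.$$
Then $\ker\psi=\mathfrak{u}_1$, the map $m$ preserves $\mathfrak{u}_1$, and $m(Y)=2Y$.

We claim that $\tr m\geq2$. The reductive algebra $\mathfrak{h}/\mathfrak{j}$ is $\mathfrak{sl}_2(\R)\oplus\mathfrak{f}_0/\mathfrak{j}$. The second component of $Y$ lies in an abelian ideal, so it is central. As $\ad Y$ is nilpotent, this component acts trivially on each composition factor of the $\mathfrak{h}$-module $\mathfrak{h}$. So $X$ and $Y$ act on these factors through $\mathfrak{sl}_2(\R)$, with $[X,Y]=2Y$. The eigenvalues of $X$ on vectors killed by $Y$ are therefore nonnegative. This applies to $\mathfrak{u}_1$ and proves the claim.

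Identify $\mathfrak{u}_0$ with $\R^{n-2}$ so that $U$ acts on $b$ by translations. Let $\beta:P\to\mathfrak{u}$ be the orthogonal projection of $b$. There is a unique $U$-invariant function $\varphi:P\to\mathfrak{u}$ for which the $U$-invariant vector field
$$\widehat{X}=X+[X,\beta]+\varphi$$
preserves $\beta$. This field is complete. Indeed, on $\{\beta=0\}$ it equals $X+\varphi$, and $\varphi$ affects neither $y$ nor $b-\beta$, so the estimate of Step 2 applies.

The field $X$ is a bracket, and $Z$ and $\mathfrak{u}$ are $\ad$-nilpotent. So all of them preserve the volume on $P$ defined by the constant fields. Consequently the field induced by $\widehat{X}$ on $P/U$ has divergence
$$Z(\psi\circ\beta)+\tr m .$$
The function $Z(\psi\circ\beta)$ is $U$-invariant. It is bounded, by the computation (\ref{ode}): for $Z$ we have $|\dot{x}|\leq C/y$, and the error term is constant because $A\in\mathfrak{u}_0$. A complete field with bounded divergence on a manifold of finite volume has mean divergence zero. Hence $Z(\psi\circ\beta)$ has mean $-\tr m\neq0$ on $P/U$.

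Let $U_1=\exp\mathfrak{u}_1$. The function $\psi\circ\beta$ identifies $P/U_1$ with $(P/U)\times\R$. The flow of $Z$ is a skew product over a volume-preserving flow on $P/U$. Let $P^+$ be the set of points along whose trajectory $\psi\circ\beta$ has a nonzero asymptotic speed, the same in both time directions. It has positive measure, by Birkhoff's theorem. An element of $G_0$ commutes with the flow and changes $\psi\circ\beta$ by a continuous function on $P/U$. By recurrence, it preserves $P^+$ up to a null set.

Each trajectory in $P^+/U_1$ crosses the slab $|\psi\circ\beta|\leq1$. It spends at least a fixed positive time there, and it has a last exit. The slab has finite volume. So the quotient of $P^+$ by the abelian group $I=\exp(\R Z\oplus\mathfrak{u}_1)$ has a Borel cross-section and a finite, nonzero, $G_0$-invariant measure. With $Q$, $H$, and $J$ as in Step 3, this is a solvable model.

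\medskip
In both cases, Proposition \ref{solvable} gives {\bf A}.

\subsection{Semisimple isotropy}
\label{section.semisimple}

\begin{defn}
\label{framed}
The orbit $O$ is \emph{framed} if there are $d\geq2$, a proper homomorphism $\rho:G_0\to PO(1,d)$ with Zariski dense image, and linear isometric embeddings $\iota_x:\R^{1,d}\to T_xO$, defined up to sign and continuous in $x\in O$, such that
$$D_xf\circ\iota_x=\pm\,\iota_{f(x)}\circ\rho(f)\qquad\mbox{for all } f\in G_0 .$$
\end{defn}

\begin{propn}
\label{semisimple}
If the isotropy is semisimple, then either {\bf A} holds or $O$ is framed.
\end{propn}

The normal bundle of $O$ is spacelike, so the restriction $G_0\to\Isom(O)$ is proper. The metric of $O$ is locally homogeneous, hence real-analytic. For each boost in the isotropy, with contracted line $\ell$, the hypersurface $\exp(\ell^\perp)$ is lightlike. It is totally geodesic, because the iterates of the boost are bounded along it and expand its normal bundle. So Theorem \ref{warped} gives $\widetilde{O}=N\times_hL$.

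Every isometry of $\widetilde{O}$ is the product of a homothety of $N$ and an isometry of $L$. The limit foliations of $O$ induce totally geodesic lightlike foliations of $N$. Thus $N$ is not de Sitter space, in which any two lightlike hyperplanes meet. Let $\Gamma=\pi_1(O)$, and let $\widehat{G}$ be the group of lifts of $G_0$ to $\widetilde{O}$.

\subsubsection{Flat case}

Suppose $N$ is Minkowski space. Disjoint hyperplanes are parallel, so each limit foliation of $G_0$ on $O$ corresponds to a null line in the vector space underlying $N$. Let $\Lambda$ be the set of these lines. Then $\Gamma$ fixes each element of $\Lambda$, and $\widehat{G}$ preserves $\Lambda$.

Suppose first that a finite-index subgroup of $\widehat{G}$ containing $\Gamma$ fixes a null line $\ell$. Let $H$ be the stabilizer of $\ell$ in $\Isom(\widetilde{O})$. Let $Q$ be the bundle of frames of $\widetilde{O}$ adapted to the product and to $\ell$. Let $I$ be the group generated by the boosts and the unipotent transformations of $N$ preserving $\ell$, acting on $Q$ by change of frame. Let $J\lhd H$ be generated by these same transformations and the translations of $N$. Then $\Gamma\backslash Q/I$ is compact and has an invariant volume. This is a solvable model, and {\bf A} holds.

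Otherwise $\Lambda$ has at least three elements. Its span is a Lorentz subspace $\R^{1,d}$ with $d\geq2$, on which $\Gamma$ acts by scalars. So the linear action of $\widehat{G}$ defines $\rho:G_0\to PO(1,d)$, and the inclusion of $\R^{1,d}$, divided by $h$, defines $\iota$. The derivative of $f\in G_0$ is $\rho(f)$ on the image of $\iota$, and it is orthogonal on the spacelike complement. Hence $\rho$ is proper, with limit set $\Lambda$. Its image has no finite orbit on null lines, and its limit set spans $\R^{1,d}$. So it is Zariski dense \cite{CG}, and $O$ is framed.

\subsubsection{Anti-de Sitter case}

Suppose $N$ is the universal cover of the quadric $\la x,x\ra=-1$ in $\R^{2,m}$, where $m\geq2$. Local homogeneity makes $h$ constant and $L$ homogeneous. Put $\mathcal{L}=\Isom(L)$. A \emph{photon} is a totally isotropic plane in $\R^{2,m}$.

\step{1}{No finite-index subgroup of $\Gamma$ fixes a null line.}

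Suppose such a subgroup fixes $\R\xi$. On the open set $\la\xi,x\ra\neq0$, the gradient of $\log|\la\xi,x\ra|$ is an invariant, complete vector field of constant divergence $m$. It descends to an open subset of a finite cover of $O$. This is impossible, because the volume is finite.

\step{2}{$\Gamma$ preserves a photon.}

Choose a divergent sequence in $G_0$, and lifts $f_k\in\widehat{G}$ moving a base point a bounded distance. Their components in $\mathcal{L}$ are bounded. After passing to a subsequence, their components on $N$ are $c_ka_kc_k'$, where $c_k$ and $c_k'$ converge. Here $a_k$ diverges in a one-parameter group of boosts that fixes a point of $N$, and it contracts a null line $\ell_0$. Let $\ell=(\lim c_k')^{-1}\ell_0$.

Suppose $\gamma\ell$ is not orthogonal to $\ell$ for some $\gamma\in\Gamma$. By the Bruhat decomposition, $c_k'\gamma c_k'^{-1}=u_kr_ku_k'$ on $N$. The three factors are bounded, $u_k$ and $u_k'$ lie in the unipotent radical of the stabilizer of $\ell_0$, and $r_ka_k^{-1}=a_kr_k$. Conjugation by $a_k$ contracts that radical. So the component of $f_k\gamma f_k^{-1}$ on $N$ is $a_k^2$, multiplied on both sides by bounded elements. Its component in $\mathcal{L}$ is bounded.

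These elements of $\Gamma$ are unbounded, yet each maps a point of a fixed compact set into a fixed compact set. This contradicts proper discontinuity. Hence $\Gamma\ell$ spans a totally isotropic subspace. By Step 1 it is a photon $\Pi$.

\medskip
The stabilizer of $\Pi$ in $O(2,m)$ is $(GL(\Pi)\times O(m-2))\ltimes J$. Here $J$ is a Heisenberg group, with one-dimensional center $Z$ and with $J/Z=\Pi\otimes\R^{m-2}$. Let $D\subset GL(\Pi)$ be the group of positive scalars, and let $H$ be the stabilizer of $\Pi$ in $\Isom(\widetilde{O})$. Up to compact factors and finite index, $H/DJ$ is $\widetilde{SL}_2(\R)\times\mathcal{L}$.

\step{3}{If $\Pi$ is the only $\Gamma$-invariant photon, then {\bf A} holds.}

In this case $\widehat{G}\subset H$. By Step 1, the Zariski closure of $\Gamma$ in $PGL(\Pi)$ has identity component $PSO(2)$ or $PSL(\Pi)$.

In the first case, $\widehat{G}$ lies in the preimage $H'\subset H$ of the normalizer of $PSO(2)$. The group $H'$ is transitive on $\widetilde{O}$. A point stabilizer is a compact extension of an abelian subgroup $I\cong\R^{m-2}$ of $J$. Taking $Q=H'$ gives a solvable model.

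In the second case, apply Lemma \ref{JGamma}. The group $\Gamma^\sharp=\overline{\Gamma J_\Gamma}$ acts properly on $\widetilde{O}$. The image of $J_\Gamma$ in $J/Z$ is $SL(\Pi)$-invariant, so it is $\Pi\otimes W$ for a subspace $W$. If $W\neq0$, then $J_\Gamma$ contains $Z$ and the unipotent groups generated by $\xi\wedge v$, for $\xi\in\Pi$ and $v\in W$. These have fixed points in $N$, contrary to properness. So $J_\Gamma\subseteq Z$.

Suppose $J_\Gamma=Z$. The orbits of $Z$ are the fibers of the projection of the quadric to $\R^{2,m}/\Pi\cong\R^m$. The volume of the quadric is the product of the parameter of $Z$ and Lebesgue measure on $\R^m$. The radial vector field on $\R^m$ is $H$-invariant. Since $\Gamma^\sharp$ acts properly, this field has a $\Gamma^\sharp$-invariant lift to $\widetilde{O}$ tangent to $N$. The lift commutes with $Z$, so its divergence is $m$. It descends to the compact manifold $O$, a contradiction.

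Thus $\Gamma\to H/J$ is proper. We claim that $\Gamma\to H/DJ$ is proper too. Otherwise there is a sequence $\gamma_k$ that is bounded in $H/DJ$ and unbounded in $H/J$. As $D$ is central in $H^0/J$, and we may take $\gamma_k\in H^0$, the conjugates $\gamma_k\gamma\gamma_k^{-1}$ of each $\gamma\in\Gamma$ range over a finite set. Since $\Gamma$ is finitely generated, some $\delta=\gamma_l^{-1}\gamma_k$ is central in $\Gamma$, with $D$-component as large as we like. Then, after replacing $\delta$ by $\delta^{-1}$ if necessary, both eigenvalues of $\delta$ on $\Pi$ have modulus greater than $1$. The plane contracted by $\delta$ is a second $\Gamma$-invariant photon, which proves the claim.

Let $\mathcal{K}$ be a maximal compact subgroup of $\mathcal{L}$. A finite-index subgroup of $\Gamma$ acts properly and cocompactly on the contractible manifold $N\times\mathcal{L}/\mathcal{K}$. It acts properly on the contractible manifold $\widetilde{SL}_2(\R)\times\mathcal{L}/\mathcal{K}$. Comparing cohomological dimensions, $m=2$ and the image of $\Gamma$ is a cocompact lattice in $H/DJ$. Now $DJ\cong\R\ltimes\R$. Take $Q=H$, and let $DJ$ serve both as the normal subgroup and as $I$. This is a solvable model.

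\step{4}{Several invariant photons.}

Two distinct $\Gamma$-invariant photons meet trivially, by Step 1. They therefore span a subspace of signature $(2,2)$. If $m>2$, the norm of the projection orthogonal to this subspace is an unbounded $\Gamma$-invariant function on $N$. So $m=2$. All the invariant photons then belong to one ruling of the null cone, a projective line on which one factor $\mathfrak{s}\cong\mathfrak{sl}_2(\R)$ of $\mathfrak{o}(2,2)$ acts.

If there are exactly two, they define two transverse null line fields on $O$, preserved by a subgroup of index at most two in $G_0$. This subgroup acts properly on the bundle of nonzero vectors, up to sign, in one of the line fields. Lemma \ref{sign} gives {\bf A}.

If there are more than two, $\Gamma$ centralizes $\mathfrak{s}$. The Killing fields in $\mathfrak{s}$ descend to $O$ and define $\iota$, with $\R^{1,2}=\mathfrak{s}$. The adjoint action on $\mathfrak{s}$ defines a proper homomorphism $\rho:G_0\to PO(1,2)$. If its image is Zariski dense, $O$ is framed. If not, a finite-index subgroup of $G_0$ preserves a photon $\Pi$ of the ruling. The other factor $\widetilde{SL}_2(\R)$ is simply transitive on $N$, so $\Gamma$ projects to a cocompact lattice in $H/DJ$. We conclude as at the end of Step 3.

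\medskip
This completes the proof of Proposition \ref{semisimple}.

\subsection{From a framed orbit to a warped product}
\label{section.propagation}

\begin{propn}
\label{propagation}
If $O$ is framed, then $\iota$ extends equivariantly to $M$, and the universal cover of $M$ is a warped product $\R^{1,d}\times_hL$ in which $\iota$ is $1/h$ times the inclusion of $\R^{1,d}$.
\end{propn}

\begin{Pf}
Let $\F$ be the limit foliation on $M$ of a sequence $f_k\in G_0$. Along $O$ we have $\F^\perp=\iota(\xi_\F)$, where the null line $\xi_\F$ is the limit of the lines most contracted by $\rho(f_k)$.

Choose limit foliations $\F_0,\ldots,\F_d$ whose lines $\xi_0,\ldots,\xi_d$ span $\R^{1,d}$ and are fixed by hyperbolic elements of $\rho(G_0)$. We take $\xi_0$ and $\xi_1$ to be the two fixed lines of one hyperbolic element. Consider the open set on which $\F_0^\perp,\ldots,\F_d^\perp$ are independent, and let $M_0$ be its component containing $O$. On $M_0$ these lines span a locally Lipschitz Lorentz subbundle $V$. Its orthogonal $V^\perp$ is tangent to the totally geodesic foliation $\bigcap\F_i$.

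\step{1}{Extension of $\iota$ to $M_0$.}

Call $x\in M$ \emph{good} if there is an isometric embedding $\iota_x:\R^{1,d}\to T_xM$ with $\F^\perp(x)=\iota_x(\xi_\F)$ for all limit foliations $\F$ of $G_0$. Since $d\geq2$, the lines $\F_i^\perp(x)$ determine $\iota_x$ up to sign, and it depends smoothly on them. The set of good points is $G_0$-invariant, and $\iota$ is equivariant on it. Its intersection with $M_0$ is closed in $M_0$.

The leaf of $V^\perp$ through a good point lies in a leaf of every $\F$. So all the lines $\F^\perp$ are parallel along it, and it consists of good points. Since $V\subseteq TO$, the interior $W$ of the good set contains $O$. The set $W\cap M_0$ is saturated by the leaves of $V^\perp$.

Let $f\in G_0$ be hyperbolic with $\rho(f)$ contracting $\xi_i$, and let $x\in W$ be recurrent under $f$. At the return times $k$, a geodesic segment of fixed size tangent to $\F_i^\perp$ at $f^kx$ lies in $W$. Applying $f^{-k}$ shows that the entire leaf of $\F_i^\perp$ through $x$ lies in $W$. Recurrent points are dense in $W$, so $\overline{W}$ is saturated by the leaves of each $\F_i^\perp$.

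Thus $\overline{W}\cap M_0$ is invariant under the local flows of a family of Lipschitz vector fields spanning $TM$. It is therefore open as well as closed in $M_0$. Hence every point of $M_0$ is good, and $M_0$ is $G_0$-invariant.

\step{2}{The structure equation.}

A measurable, locally bounded, $G_0$-invariant tensor field on $M_0$ is $SO^0(V)$-invariant at almost every point. Indeed, apply recurrence in both time directions to a hyperbolic element $f$. It shows that the tensor is fixed by the boosts along the axis of $\rho(f)$. By Zariski density, countably many such groups of boosts generate $SO^0(1,d)$.

Apply this to $(\nabla\iota)\circ\iota^{-1}$, which is defined almost everywhere. For every field $u=\iota(\xi)$, with $\xi\in\R^{1,d}$ constant, we obtain
\begin{equation}
\label{structure}
\nabla_Xu=c\,X_V\times u-\la X,u\ra\,\eta .
\end{equation}
Here $\eta$ is a locally bounded section of $V^\perp$, and $c$ is a locally bounded function. The vector $X_V$ is the projection of $X$ to $V$. The cross product is transported from $\R^{1,2}$, and this term is absent unless $d=2$.

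Differentiate (\ref{structure}) in the sense of distributions. This is legitimate because $\iota$ is Lipschitz. We find that
$$(Xc)\,Y_V\times u-(Yc)\,X_V\times u+\la X,u\ra\nabla_YH_\eta-\la Y,u\ra\nabla_XH_\eta ,\qquad H_\eta=\eta,$$
equals $R(X,Y)u$ plus a smooth function of the point and of $\iota$, $c$, and $\eta$. The $V$-component of $\nabla\eta$ is determined by differentiating $\la\eta,u\ra=0$. As $X$, $Y$, and $u$ vary, the expression above determines the $V^\perp$-component of $\nabla\eta$, and also $dc$ when $d=2$. So the first derivatives of $(\iota,c,\eta)$ are smooth functions of the point and of $(\iota,c,\eta)$. By induction, all three are smooth.

Equation (\ref{structure}) gives $du^\flat=\eta^\flat\wedge u^\flat+2c\,{*u}$, where ${*u}(X,Y)=\la X_V\times u,Y\ra$. Applying $d$ again,
$$d\eta^\flat\wedge u^\flat+2(dc+c\,\eta^\flat)\wedge{*u}=0 .$$
By $SO^0(V)$-invariance, $d\eta^\flat$ and $dc$ vanish whenever an argument lies in $V$. The two terms therefore vanish separately. So locally $\eta^\flat=d\log h$ for a positive function $h$, and $ch$ is constant. By (\ref{structure}), each $Z=hu$ is a Killing field. Let $Z_i$ be the one corresponding to a generator of $\xi_i$.

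\step{3}{$M_0=M$.}

Follow a path of finite length in $M_0$ tending to a point $x$. The pairs $(Z_i,\nabla Z_i)$ solve a linear differential equation along it, so they converge. The Gram matrix of the $Z_i$ is $h^2$ times a constant invertible matrix. Hence $h$ converges, and \emph{$x\in M_0$ unless $h\to0$}.

Suppose $c\neq0$. For $u$ spanning $\F_0^\perp$, equation (\ref{structure}) shows that $|c|$ is bounded in terms of the Lipschitz constant of $\F_0$. So $h$, a constant multiple of $1/c$, cannot tend to $0$, and $M_0=M$. The fields $u/c$ are then global Killing fields spanning $\mathfrak{sl}_2(\R)$, which we have excluded. Thus $c=0$.

Now (\ref{structure}) gives $\nabla_X\nabla h=-h\,R(X,u)u$ for $u$ unit spacelike and $X\perp u$. At each point we can choose two orthonormal vectors $u$ in $V\cap s^\perp$. It follows that $|\nabla^2h|\leq Ch$, with $C$ uniform on $M_0$. So there is $\epsilon>0$ such that, for every $y\in M_0$, the function $h$ stays above $h(y)/2$ on the half-ball
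$$\exp_y\{X:|X|\leq\epsilon,\ dh(X)\geq0\}.$$
This half-ball therefore lies in $M_0$, and it contains a point of a fixed finite net of $M$. Consequently $M_0$ has finite diameter in its own path metric.

The tensor $\nabla Z_i$ is skew-symmetric. Modulo $\F_i^\perp$ it is bounded by $C|Z_i|$, since $\F_i$ is Lipschitz. Together these facts give $|\nabla Z_i|\leq C'|Z_i|$. So the functions $r_{ij}=\log(|Z_i|/|Z_j|)$, which are globally defined on $M_0$, have bounded gradient. They are therefore bounded.

Suppose $x\in\partial M_0$. If $\F_0^\perp(x)\neq\F_1^\perp(x)$, boundedness of the $r_{ij}$ shows that the Gram matrix of the vectors $Z_i/|Z_i|$ stays nondegenerate near $x$. Then $x\in M_0$, which is false. So $\F_0^\perp(x)=\F_1^\perp(x)$.

Let $\rho(f)$ have eigenvalues $e^{\lambda}$ and $e^{-\lambda}$ on $\xi_0$ and $\xi_1$, with $\lambda\neq0$. For fixed $k$, the factors by which $Df^k$ stretches $\F_0^\perp(y)$ and $\F_1^\perp(y)$ have the same limit as $y\to x$. Hence
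$$r_{01}(f^ky)-r_{01}(y)\longrightarrow-2k\lambda .$$
For large $k$ this contradicts boundedness. So $M_0=M$.

\step{4}{The warped product.}

On the universal cover, $h$ is globally defined. The Killing fields $hu$ commute. They are complete, since $u$ is bounded and $h$ is constant along $V$. The forms $u^\flat/h$ are closed and define a map to $\R^{1,d}$, equivariant for the resulting action of $\R^{1,d}$ by translations. If $L$ is a fiber of this map, the universal cover is $\R^{1,d}\times_hL$.
\end{Pf}

\subsection{Arithmeticity}
\label{section.arithmetic}

We keep the conclusion of Proposition \ref{propagation}, and now write $V$ for the vector space $\R^{1,d}$. Let $H$ be the group of isometries of $V\times_hL$ of the form
$$(v,x)\mapsto(\lambda Av+t,\ \varphi(x)),\qquad \lambda>0,\ A\in O(1,d),\ t\in V,\ \varphi\in\Isom(L).$$
The scalar $\lambda$ is determined by $h\circ\varphi=h/\lambda$. The group $\Gamma=\pi_1(M)$ lies in $H$ and has $A=\pm1$. Let $\widehat{G}$ be its normalizer in $H$. Then $\widehat{G}/\Gamma$ is a subgroup of $G$ containing $G_0$. The map $g\mapsto\pm A$ extends $\rho$ to a proper homomorphism on it. We must show that the image is arithmetic.

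\step{1}{A torus.}

The subgroup of $H$ with $A=\pm1$ preserves a Riemannian metric. So $\Gamma$ is a cocompact lattice in $\overline{\Gamma V}$, and $\Gamma\cap S$ is a lattice in $S=(\overline{\Gamma V})^0$. By Theorem \ref{auslander}, $S$ is solvable.

By Mostow's theorem (\cite{Ra}, 3.3), a lattice in a simply connected solvable group projects discretely modulo the nilradical. Here the nilradical contains $V$, and the lattice is dense modulo $V$. So $S$ is nilpotent; compare Carri\`ere's theorem on Riemannian foliations \cite{Ca}. It acts on $V$ by scalars, so $V$ is central in $S$.

The center of the universal cover of $S$ is rational with respect to the lattice. Let $T$ be its smallest rational subspace containing $V$, and let $\Gamma_T$ be the lattice in $T$. The group $\widehat{G}$ acts linearly on $T$, preserving $\Gamma_T$. The complexification $T_\C$ is the sum of the conjugates of $V_\C$ under $\operatorname{Aut}(\C)$. The module $V_\C$ is irreducible, and $\Gamma$ acts by scalars on each conjugate.

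Since $\varphi(\Gamma)$ is cocompact on $L$, each element of $\widehat{G}/\Gamma$ has a lift with $\varphi$ in a fixed compact set. These lifts are bounded on $T/V$, where they act through $\operatorname{Ad}\varphi$, and they are unbounded on $V$. So $V_\C$ occurs in $T_\C$ with multiplicity one. It follows that $V$ is defined over a number field $K\subset\R$, and that
$$T_\C=\bigoplus_{\sigma:K\to\C}V^\sigma$$
is irreducible over $\Q$. The kernel of $T\to S$ spans a rational submodule. It cannot span $T$, because $V$ is closed and noncompact in $S$. Thus $T$ is a closed vector subgroup of $H$, and $\Gamma\cap T=\Gamma_T$.

\step{2}{The arithmetic group.}

The Lorentz form $q$ on $V$ is, up to scale, the only one preserved conformally by $\widehat{G}$. So we may take it to be defined over $K$.

Let $\Delta\subseteq\widehat{G}$ be any subgroup whose image has finite index in $\widehat{G}/\Gamma$. Let ${\bf D}$ be the derived group of the identity component of its Zariski closure in $GL(T)$. This is a $\Q$-subgroup of $\operatorname{Res}_{K/\Q}SO(q)$, and it maps onto $SO^0(V)$. Commutators in $\widehat{G}$ are uniformly bounded on $\bigoplus_{\sigma\neq id}V^\sigma$, because there each element is a scalar times a bounded element on each summand. So the real points of ${\bf D}$ have compact image on this sum.

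Since $SO^0(1,d)$ has no nontrivial compact quotient, ${\bf D}$ contains the factor $SO^0(V)$. By Galois conjugation,
$${\bf D}=\operatorname{Res}_{K/\Q}SO(q).$$
Compactness of the other factors shows that $K$ is totally real and $q$ is admissible.

\step{3}{A connected group centralizing $\Gamma$ modulo $T$.}

Let $Z_H$ be the closed subgroup of elements of $H$ that normalize $T$ and commute with $\Gamma$ modulo $T$. It contains $\ker\varphi=O(1,d)\ltimes V$. So $\varphi(Z_H)$ is closed in $\Isom(L)$.

Let $\gamma_1,\ldots,\gamma_l$ generate $\Gamma$. The group $\varphi(\Gamma T)$ is closed, with identity component $\varphi(T)$. If $g\in\widehat{G}$ has $\varphi(g)$ close enough to the identity, then each $[g,\gamma_i]$ lies in $T$, and so $g\in Z_H$. Thus $\varphi(Z_H)$ contains the identity component of $\overline{\varphi(\widehat{G})}$. As $\varphi(\Gamma)$ is cocompact in $\Isom(L)$, the subgroup
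$$\Delta=\widehat{G}\cap Z_H^0$$
has image of finite index in $\widehat{G}/\Gamma$.

\step{4}{Construction of isometries.}

The group $Z_H$ acts by conjugation on the affine space
$$T\times\gamma_1T\times\cdots\times\gamma_lT,$$
which contains the lattice $\Gamma_T\times\gamma_1\Gamma_T\times\cdots\times\gamma_l\Gamma_T$. This defines a representation $\Psi:Z_H\to GL_m(\R)$ for some $m$. An element of $Z_H$ normalizes $\Gamma$ exactly when its image lies in $GL_m(\Z)$.

Let ${\bf B}$ be the derived group of the identity component of the Zariski closure of $\Psi(\Delta)$. It is defined over $\Q$. A connected linear Lie group contains the connected derived group of its Zariski closure (\cite{Bo2}, 7.9). So $\Psi(Z_H^0)$ contains ${\bf B}(\R)^0$. Every element of ${\bf B}(\Z)\cap{\bf B}(\R)^0$ is therefore the image of an element of $\widehat{G}$.

The action on $T$ gives a surjective $\Q$-morphism ${\bf B}\to{\bf D}$. Such a morphism maps arithmetic subgroups onto arithmetic subgroups (\cite{Bo1}, \S 8). Hence $\rho(\widehat{G})$ contains a finite-index subgroup of $O(q,\mathcal{O}_K)$, which is a lattice in $PO(1,d)$.

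A closed subgroup of $PO(1,d)$ containing a lattice is discrete or open. But $\rho(\widehat{G})$ has a finite-index subgroup whose commutators come from ${\bf D}(\Z)$, so it is not open. It is thus commensurable with $O(q,\mathcal{O}_K)$. The kernel of $\rho$ in $\widehat{G}/\Gamma$ is compact, and case {\bf C} holds.

\medskip
The three cases exclude one another. In {\bf A} the group $G$ is amenable. In {\bf B} and {\bf C} it is not, and $G^0$ is noncompact only in the former. Theorem \ref{mainthm} is proved.

\subsection{Proof of the corollary}

Each of the three groups $G_1/C$ is compactly generated, and hence so is $G$. In case {\bf B}, $G/G^0$ is finite. In case {\bf C}, it is virtually a finite extension of an arithmetic lattice of simplest type, so it is finitely presented.

In case {\bf A}, let $\Delta=G_1/C\subseteq\Isom(\R^k)$. The connected group $\Delta^0$ has orbits that are affine subspaces. These orbits are parallel, and they are parametrized by a Euclidean space on which $\Delta/\Delta^0$ acts properly and isometrically. By Bieberbach's theorem, $\Delta/\Delta^0$ is virtually $\Z^r$.

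The examples of Section \ref{section.examples} realize all the infinite groups on the list. A generic flat Lorentz torus gives $r=0$.

\end{document}
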